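\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pn}{\mathsf n}
\newcommand{\ps}{\mathsf s}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Thurston norm with prescribed fibered faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine which patterns of fibered and non-fibered faces occur on the Thurston balls of closed hyperbolic $3$-manifolds. Take a norm on $\R^n$ whose unit ball is a polyhedron with rational vertices, and any symmetric set of its top-dimensional faces. We construct a closed hyperbolic $3$-manifold whose Thurston norm, in an integral basis, is a multiple of the given norm, and whose fibered faces are exactly the chosen ones. This classifies the Bieri--Neumann--Strebel invariants of closed oriented hyperbolic $3$-manifolds. We also show that the multiple cannot be bounded in any fixed dimension $n\ge4$: there, almost no integral norm is the Thurston norm of a closed hyperbolic $3$-manifold whose top-dimensional faces are all fibered.
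\end{abstract}

\section{Introduction}
Thurston \cite{norm} showed that the fibrations over the circle of a closed oriented hyperbolic $3$-manifold $M$ are described by a finite object. The least complexity of a surface dual to a class defines a norm $x_M$ on $H^1(M;\R)$, whose unit ball is a symmetric polyhedron with rational vertices. The classes of the fibrations are the integral points of the open cones over certain top-dimensional faces, the \emph{fibered faces}, which come in opposite pairs. One would like to know which polyhedra, marked with which sets of faces, arise in this way. See \cite{kitayama,flt} for background.

\bigskip

For polygons, Thurston gave realisations in which the fibered edges can be prescribed \cite[Section 4]{norm}. His construction relies on the fact that a polygonal norm is a sum of absolute values of linear functionals. Sane \cite{sane} extended it to many intersection norms of surfaces, obtaining manifolds without fibered faces. Cigna \cite{cigna} realised every rational sum of absolute values on a graph manifold, modulo the null-space of the norm and in a rational basis. He also found the limits of this class: the top-dimensional faces of a graph manifold are all fibered or all non-fibered, and its unit ball cannot be a cube of dimension $\ge3$. Outside this setting there are computations for particular families (for example \cite{psv,bt,cigna2}), and towers of covers in which the number of fibered faces grows \cite{dr,agol}. These do not allow one to choose the fibered cones.

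Our main result says that Thurston's theorem already lists all the restrictions on the shape of the marked ball.

\bigskip

\noindent\textbf{Theorem \ref{thm: main}.} \textit{Let $n\ge2$, let $\|\cdot\|$ be a norm on $\R^n$ whose unit ball is a polyhedron with rational vertices, and let $\mathcal F=-\mathcal F$ be any set of top-dimensional faces of this ball. There exist a closed oriented hyperbolic $3$-manifold $M$, an isomorphism $H^1(M;\Z)\cong\Z^n$ and an integer $D>0$ such that $x_M=D\|\cdot\|$ and the fibered cones of $M$ are exactly the open cones over the faces in $\mathcal F$.}

\bigskip

For instance, a cube of any dimension is the Thurston ball of a manifold with all top-dimensional faces fibered. Nearly all the work goes into the fibered faces, since each of them requires a different product structure on the same manifold. Through \cite{bns} we obtain a classification in which no scaling factor appears.

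\bigskip

\noindent\textbf{Corollary \ref{cor: bns}.} \textit{Let $n\ge2$. A subset of $S^{n-1}$ is the Bieri--Neumann--Strebel invariant of the fundamental group of a closed oriented hyperbolic $3$-manifold, in an integral basis, if and only if it is the radial projection of a symmetric union of open top-dimensional faces of a symmetric compact convex $n$-dimensional polyhedron with rational vertices.}

\bigskip

The planar case might suggest that $D$ can be bounded in terms of $n$, or that it is only needed for small norms. Our second result shows that both expectations are false. Call a norm \emph{$L$-bounded} if it is at most $L$ on the standard basis vectors.

\bigskip

\noindent\textbf{Theorem \ref{thm: count}.} \textit{For each $n\ge2$ there is a constant $C$ such that, for $L\ge 2$, at most $\exp(CL^2\log L)$ of the $L$-bounded norms on $\R^n$ are, in an integral basis, the Thurston norm of a closed oriented hyperbolic $3$-manifold with all top-dimensional faces fibered.}

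\bigskip

For $n\ge4$ there are at least $\exp(cL^{12/5})$ integral $L$-bounded norms. So, for any $D_0$, almost all of them need a factor $D>D_0$ if all faces are to be fibered (Corollary \ref{cor: unbounded}).

\bigskip

To prove Theorem \ref{thm: main} we encode the manifold by a weighted $2$-complex, whose edges carry one orientation for each pair of opposite faces. We ask that all ascending and descending links be connected. This is the condition of Bestvina--Brady Morse theory \cite{bb}, which was applied to fibering in \cite{jnw}. The relation between polyhedral norms and flows in periodic weighted graphs is known from homogenization \cite{ck}. The main new step is Theorem \ref{thm: fill}, which subdivides a vertex into vertices of two elementary kinds, compatibly with all the orientations at once. The first kind corresponds to a product. The second corresponds to a cover of a handlebody with three product structures. This handlebody is one of the blocks of \cite{agolsmall}, and its three structures mirror the three taut structures of an ideal tetrahedron \cite{lackenby}.

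The proof of Theorem \ref{thm: count} combines the comparison between the Thurston norm and hyperbolic area (cf.\ \cite{bd}) with a count of zero patterns of determinants. It was suggested by the use of linear algebra to compress the cuts of a graph in \cite{kw}.

\bigskip

\noindent\textbf{Structure of the paper.} Section \ref{sec: prelim} collects the facts we use about the Thurston norm and introduces signed complexes. In Section \ref{sec: manifold} we turn a signed complex with elementary vertices into a hyperbolic manifold, and we compute its norm and its fibered cones. Section \ref{sec: fill} contains the subdivision theorem. Theorem \ref{thm: main} is proved in Section \ref{sec: char} and Theorem \ref{thm: count} in Section \ref{sec: count}.

\section{Preliminaries}\label{sec: prelim}
\subsection{Thurston norm and sutured manifolds}
Let $M$ be a closed oriented $3$-manifold. For $\phi\in H^1(M;\Z)$, the number $x_M(\phi)$ is the minimum of $-\chi(S)$ over the embedded oriented surfaces $S$ dual to $\phi$, where sphere components are not counted. A surface attaining the minimum is \emph{norm-minimising}. A rational class is \emph{fibered} if a positive multiple of it is dual to the fiber of a fibration over $S^1$.

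\begin{theorem}[{\cite[Theorems 1--5]{norm}}]\label{thm: thurston}
If $M$ is hyperbolic, then $x_M$ extends to a norm on $H^1(M;\R)$ whose unit ball is a polyhedron with rational vertices. The fibered classes are the rational classes in the open cones over some of the top-dimensional faces. A norm-minimising surface without spheres or tori which is dual to a fibered class is isotopic to a union of fibers.
\end{theorem}

We use sutured manifolds as in \cite{gabai}. A sutured manifold is \emph{taut} if it is irreducible and its horizontal boundary $R_+\cup R_-$ is incompressible and norm-minimising. Products $R\times[0,1]$, where $R$ has no sphere components, are taut. So is a solid torus with four longitudinal sutures.

\begin{theorem}[{\cite[Lemmas 3.5 and 3.12]{gabai}, \cite[Theorem 3.6]{scharlemann}}]\label{thm: taut}
Suppose that a sutured manifold is decomposed along annuli, each joining an essential curve of $R_-$ to an essential curve of $R_+$. If the result is taut, so is the original sutured manifold. If a closed manifold cut along an oriented surface $S$ is a taut sutured manifold, then $S$ is norm-minimising.
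\end{theorem}

\subsection{Signed graphs and signed complexes}
Fix $k\ge1$. A \emph{type} is a vector in $\{\pm1\}^k$.

\begin{definition}[Signed graphs]
A \emph{signed graph} is a finite simple graph in which each vertex $v$ has a type $t(v)=(t_1(v),\dots,t_k(v))$ and a weight $m(v)\in\Q_{>0}$. It is \emph{balanced} if $\sum_v m(v)t(v)=0$. Its $2k$ \emph{sides} are the subgraphs induced on the sets $\{t_i=1\}$ and $\{t_i=-1\}$. It is \emph{admissible} if it is balanced and its sides are nonempty and connected. A vertex adjacent to all the others is \emph{universal}.

A signed graph is \emph{parallel} if it is admissible and only two opposite types occur in it. It is \emph{tetrahedral} if it is a balanced complete graph on four vertices of equal weight. In either case we call it \emph{elementary}.
\end{definition}

\begin{definition}[Signed complexes]
A \emph{signed complex} is a finite connected $2$-complex $K$ in which each oriented edge $e$ has a type and a positive rational weight, with $t(\bar e)=-t(e)$ and $m(\bar e)=m(e)$ for the reversed edge $\bar e$. The $2$-cells, called \emph{cells}, are attached along cyclically reduced edge paths. Around each cell, each sign $t_i$ changes either twice or four times. In the second case the cell is an \emph{$i$-saddle}.

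The \emph{link} of a vertex is the signed graph on the oriented edges leaving it, where $e$ and $e'$ are adjacent if some cell makes the \emph{turn} $\bar e e'$ or its reverse. The sign $t_i$ changes at this turn if and only if $t_i(e)=t_i(e')$.
\end{definition}

If all links are balanced, the sum $\sum m(e)t_i(e)\,e$ over the unoriented edges is a well-defined cycle. We call its class $u_i\in H_1(K;\Q)$. Let $U_i\subset H^1(K;\R)$ be the open cone of classes represented by a cocycle $\omega$ with $t_i(e)\omega(e)>0$ for all $e$. If the class is rational, $\omega$ can be chosen rational.

\section{The manifold of a signed complex and its Thurston norm}\label{sec: manifold}
The goal of this section is the following statement.

\begin{theorem}\label{thm: model}
Let $K$ be a signed complex with elementary links. For every sufficiently divisible integer $N>0$ there are a closed oriented hyperbolic $3$-manifold $M$ and an isomorphism $H^1(K;\Z)\cong H^1(M;\Z)$ such that, for every $i$:
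\begin{enumerate}
\item $x_M(\phi)=N\phi(u_i)$ for all $\phi\in U_i$;
\item a rational class in $U_i$ is fibered if and only if $K$ has no $i$-saddle.
\end{enumerate}
\end{theorem}

We begin with the blocks for the tetrahedral vertices.

\begin{lemma}\label{lemma: block}
Let $n_{jl}\ge2$ be even integers, for $1\le j<l\le4$. For every large even $d$ there is an oriented handlebody $X$ with the following properties.
\begin{enumerate}
\item $\partial X$ is the union of four disjoint connected surfaces $F_1,\dots,F_4$ of Euler characteristic $-d$ and, for each $j<l$, of $n_{jl}$ annuli joining $F_j$ to $F_l$.
\item For every splitting of the four surfaces into two pairs, $X$ is a product $R\times[0,1]$ whose top and bottom each consist of one pair and of the annuli within that pair.
\item $H_1(X)$ is generated by the images of the groups $H_1(F_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
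View $S^3$ as the double of a tetrahedron, and let $X_1$ be the exterior of the $1$-skeleton. Its boundary consists of a pair of pants $F_j$ around each vertex and an annulus around each edge. Removing neighbourhoods of two opposite edges from $S^3$ leaves $S^2\times[0,1]$, in which the other four edges are vertical. So (2) holds for $X_1$, and hence for its finite covers.

The manifold $X_1$ retracts to the dual graph, which has two vertices and four edges. Give colour $j$ to the edge crossing the triangle opposite to the vertex $j$. A connected cover of degree $d$ corresponds to a connected bipartite graph $\Theta$ with $2d$ vertices, each meeting one edge of each colour. The components of the preimage of $F_j$ are homotopy equivalent to the components of the subgraph of colours $\ne j$. Write $\{j',l'\}$ for the complement of $\{j,l\}$, and $g_{jl}$ for the number of cycles coloured $j$ and $l$. Then there are $g_{j'l'}$ annuli between the preimages of $F_j$ and $F_l$. We need graphs $\Theta$ with prescribed $d$ and $g_{jl}$ such that
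\begin{center}
$(*)$\quad the four three-coloured subgraphs are connected and generate $H_1(\Theta)$.
\end{center}

Choose edges $xy$ of colour $j$ and $x'y'$ of colour $l$, with $x,x'$ in the same part. Add two vertices $a,b$, joined by edges of colours $j'$ and $l'$. Replace $xy$ by edges $xb,ay$ of colour $j$, and $x'y'$ by edges $x'b,ay'$ of colour $l$. This move raises $d$ and $g_{j'l'}$ by one. It raises $g_{jl}$ by one if the chosen edges lie on the same two-coloured cycle (a \emph{split}), and lowers it by one otherwise (a \emph{merge}). The other four numbers do not change.

The move preserves $(*)$. Any three colours include $j'$ or $l'$, so old three-coloured paths can be rerouted through $ba$. They also include $j$ or $l$, so $a$ and $b$ are reached. The new homology is generated by the rerouted old cycles, the new bigon, and a cycle formed by $xbx'$ and a rerouted old path from $x'$ to $x$. This last cycle can be taken with colours $j,l,j'$.

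Start from $X_1$, which satisfies $(*)$. One split for each of the three splittings of the colours gives $d=4$ and all $g_{jl}=2$. A split followed by a merge, both on $\{j,l\}$, raises only $g_{j'l'}$ and $d$, each by two. A merge on $\{j,l\}$ followed by a merge on $\{j',l'\}$ raises only $d$, by two. So we reach all the required values.
\end{proof}

Let $R$ be a compact connected oriented surface with $\chi(R)<0$. Two pants decompositions of $R$ form a \emph{generic pair} if they have no isotopy class of curves in common and if, together with $\partial R$, they span $H_1(R;\Q)$.

Any pair can be made generic by moving one decomposition with a homeomorphism fixing $\partial R$. Indeed, each decomposition spans a Lagrangian in the homology of the capped-off surface, and we first make these transverse. The curves then span that homology modulo some prime. If $R$ is not a pair of pants, we finish by applying a high power of a pseudo-Anosov map, chosen to act trivially on homology modulo that prime.

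\begin{construction}\label{construction}
Let $K$ have elementary links. Replace each cell by two copies, and take $N$ such that all the numbers $Nm(e)$ are large even integers. For each oriented edge $e$, the \emph{face} $F_e$ is a connected oriented surface with $\chi(F_e)=-Nm(e)$, with one boundary circle for each passage of a cell along $e$ or $\bar e$. Fix a pants decomposition of each face.

For each vertex $v$ we take an oriented \emph{block} $X_v$. Its boundary consists of the faces $F_e$, for $e$ leaving $v$, and of one annulus for each turn of a cell at $v$, joining the circles of the two corresponding passages. If the link is tetrahedral, use Lemma \ref{lemma: block}. If it is parallel, the faces of each type and the annuli between them form a connected surface. These two surfaces have the same Euler characteristic, and the remaining annuli match their boundary circles. So we can take $X_v=R\times[0,1]$ with these surfaces as top and bottom. The curves in the faces and the cores of the horizontal annuli give two pants decompositions of $R$, and we arrange that they form a generic pair. In both cases:
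\begin{center}
$(**)$\quad for every $i$, the block is a product whose top (resp.\ bottom) consists of\\ the faces with $t_i=1$ (resp.\ $t_i=-1$) and the annuli between them.
\end{center}

For each edge, join $F_e$ to $F_{\bar e}$ by a \emph{slab} $F_e\times[0,1]$. Do this compatibly with the orientations, matching the circles of each passage, and so that the two pants decompositions form a generic pair. The result has one boundary torus for each cell. Fill it with $\mathbb D\times S^1$, where $\mathbb D$ is a disc and the boundary circles of the faces are of the form $\{\mathrm{pt}\}\times S^1$. We call any closed manifold $M$ obtained in this way a \emph{model} of $K$. Collapsing the blocks to vertices, the slabs to edges and the solid tori to cells gives a map $M\to K$, which is surjective on fundamental groups.
\end{construction}

\begin{proposition}\label{prop: hyperbolic}
Some model $M$ is hyperbolic and is such that $H^1(K;\Z)\to H^1(M;\Z)$ is an isomorphism.
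\end{proposition}
\begin{proof}
Let $M_0$ be a model. Let $\mathcal L\subset M_0$ consist of the cores of the solid tori and the pants curves of all the faces, and let $E$ be its exterior. The pairs of pants cut $E$ into the blocks and the slabs. The boundary of each such piece is a union of incompressible pants and of \emph{marked annuli}, which lie in $\partial E$. In particular $E$ is irreducible. Distinct marked annuli of a piece have non-homotopic cores. For slabs and parallel blocks this follows from genericity. In a tetrahedral block, any two cores are distinct pants curves or boundary curves of the top of one of the product structures.

Let $\Sigma\subset E$ be an incompressible torus meeting the pants minimally. No piece contains an incompressible torus, so $\Sigma$ is cut into incompressible annuli, along curves which are peripheral in the pants. The two ends of such an annulus $A$ are parallel to the same marked annulus. After an isotopy they lie in the top of a product structure on the piece, so $A$ is boundary-parallel there \cite[Proposition 3.1]{waldhausen}. By minimality, $A$ is parallel to a neighbourhood of the marked annulus. Hence $\Sigma$ is boundary-parallel in $E$. An atoroidal Seifert manifold has at most three boundary components, and $E$ has more. So $E$ is hyperbolic \cite{thurston82}.

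On the $j$-th boundary torus, let $\lambda_j$ be the slope of the marked annuli and $\mu_j$ the meridian, with $\mu_j\cdot\lambda_j=1$. Let $M_q$ be the filling along all the slopes $\mu_j+q\lambda_j$. It is again a model: we have changed the gluings along faces by Dehn twists about pants curves, and the choice of the discs $\mathbb D$. It is hyperbolic for large $q$, by the hyperbolic Dehn filling theorem \cite{thurston82}.

Now use rational coefficients. The kernel of $H_1(M_0)\to H_1(K)$ is generated by the homology of the blocks. By genericity and Lemma \ref{lemma: block}(3), it is the span of the components of $\mathcal L$. So the cokernel of $H_1(\partial E)\to H_1(E)$ is $H_1(K)$. The kernel $Z$ of this map is Lagrangian. If $\sum a_j(\mu_j+q\lambda_j)$ and $\sum a_j'(\mu_j+q'\lambda_j)$ both lie in $Z$, then $(q'-q)\sum a_ja'_j=0$. A family of pairwise orthogonal nonzero vectors is finite. Therefore, for all but finitely many $q$, the filling slopes span a complement of $Z$, and $b_1(M_q)=b_1(K)$. Since $M_q\to K$ is surjective on fundamental groups, it induces an isomorphism on integral first cohomology.
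\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: model}]
Take $M$ from Proposition \ref{prop: hyperbolic}. By homogeneity and continuity, we may assume that $\phi$ is represented by a cocycle $\omega$ with even integer values and $t_i(e)\omega(e)>0$. Orient the edges so that $t_i=1$. In the slab of $e$ place $\omega(e)$ parallel copies of $F_e$, co-oriented by $e$.

On the boundary of each disc $\mathbb D$ the cocycle has a primitive $h$, which is even at the vertices. The copies of the faces arrive at the points where $h$ is a half-integer. If $t_i$ changes twice around the cell, then $h$ has one maximum and one minimum, and we join the points of equal height by chords. For an $i$-saddle, choose an integer $h_0$ strictly between the two local minima and the two local maxima. Then join the points of equal height which lie in the same component of $\{h\ne h_0\}$. Adding the annuli $(\text{chord})\times S^1$, we obtain a closed surface $S$ dual to $\phi$. Its components have negative Euler characteristic, and
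$$-\chi(S)=N\sum_e m(e)\omega(e)=N\phi(u_i).$$

The chords cut $\mathbb D$ into a half-disc at each local extremum, some rectangles and, for an $i$-saddle, one octagon. Give each block the $i$-th product structure from $(**)$. A half-disc times $S^1$ is a collar on an annulus in the top or bottom of a block. A rectangle times $S^1$ is a product, attached to blocks or to parts of slabs along vertical annuli. Hence $M'$, the manifold $M$ cut along $S$, is a product together with one solid torus $V$ for each $i$-saddle. Each $V$ has four longitudinal sutures and is attached along these four vertical annuli. By Theorem \ref{thm: taut}, $M'$ is taut and $S$ is norm-minimising. This proves (1).

If there is no $i$-saddle, then $M'$ is a product and $\phi$ is fibered. Otherwise, the Mayer--Vietoris sequence gives $H_1(M',R_-)\cong\bigoplus_V H_1(V,V\cap R_-)$, which is nonzero because $V\cap R_-$ is disconnected. So $M'$ is not a product, and $\phi$ is not fibered by Theorem \ref{thm: thurston}.
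\end{proof}

\section{Subdividing a vertex}\label{sec: fill}
We now show that a very general vertex can be replaced by a complex of elementary ones.

\subsection{Subdivisions and moves}
\begin{definition}[Subdivisions]
Consider a signed complex without saddles, with $H_1=0$, and with no closed edge path along which some $t_i$ is constant. Declare some vertices of valence one, but not all the vertices, to be \emph{ends}, and call their edges \emph{legs}. Fix a finite set of \emph{arcs}: reduced paths joining two distinct ends, along which each $t_i$ changes at most once. Links are taken only at the vertices which are not ends, and they record the turns of both cells and arcs.

Let $\Lambda$ be the signed graph on the legs, oriented towards the ends, in which two legs are adjacent if an arc joins them. We call the complex a \emph{subdivision} of $\Lambda$. A signed graph is \emph{fillable} if it has a subdivision with elementary links.
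\end{definition}

The \emph{star} of $\Lambda$ is the subdivision with a single link, equal to $\Lambda$. So elementary graphs are fillable. A fillable graph is balanced, and it stays fillable when its weights are rescaled.

\begin{lemma}\label{lemma: substitution}
A signed graph which has a subdivision with fillable links is fillable. If $K$ is a signed complex with fillable links, there is a signed complex $K'$ with elementary links and an identification $H_1(K';\Z)=H_1(K;\Z)$ such that $u_i'=u_i$ and $U'_i\supset U_i$, and $K'$ has an $i$-saddle if and only if $K$ has one.
\end{lemma}
\begin{proof}
In both cases, replace each vertex other than an end by a subdivision of its link with elementary links, and identify the legs with the incident edges. Replace each old cell or arc by all the paths obtained by choosing, for each of its turns, an arc joining the two corresponding legs. An arc between $e$ and $e'$ has one change of $t_i$ if $t_i(e)=t_i(e')$ and none otherwise, exactly like the turn. Every arc of the inserted complexes is used, so their links are unchanged.

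Collapsing the inserted complexes gives back the old complex, with repeated cells. Since they are connected and have $H_1=0$, the collapse is an isomorphism on $H_1$, and it sends $u_i'$ to $u_i$. A closed path of constant sign either lies in an inserted complex, which is impossible, or projects to such a path. Finally, each inserted complex has a function on its vertices which increases along the edges with $t_i=1$. Adding a small multiple of its coboundary to a pulled-back cocycle shows that $U_i\subset U_i'$.
\end{proof}

When vertices are identified, their weights are added, and loops and repeated edges are discarded.

\begin{lemma}\label{lemma: moves}
Let $\Lambda$ and $\Lambda'$ be signed graphs.
\begin{enumerate}
\item[(a)] \emph{Contraction.} Let $u,v\in\Lambda$ be adjacent and of equal type. Then $\Lambda$ is fillable if and only if the graph $\Lambda/uv$ obtained by identifying them is fillable.
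\item[(b)] \emph{Gluing.} Let $z\in\Lambda$ and $z'\in\Lambda'$ have equal weights and opposite types. Choose a set of pairs $(u,u')$ of neighbours of $z$ and $z'$, in which every such neighbour occurs. Suppose that, for each pair, $t_i(u)=t_i(z)$ implies $t_i(u')=t_i(z)$. If $\Lambda$ and $\Lambda'$ are fillable, so is $(\Lambda-z)\sqcup(\Lambda'-z')$ with an edge $uu'$ added for each pair.
\item[(c)] Let $u,v\in\Lambda$ be adjacent and of opposite types. If $\Lambda$ is fillable, it stays so when $m(u)$ and $m(v)$ are increased by the same rational amount.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we give a subdivision whose links are the given graphs or are parallel, and apply Lemma \ref{lemma: substitution}.

(a) In the star of $\Lambda$, make the legs $u$ and $v$ end at a common new vertex, from which a new leg starts. Fill the bigon with a cell, in place of the arc $uv$, and extend the other arcs. Conversely, in the star of $\Lambda/uv$, make the merged leg fork into two legs $u,v$, and take one arc for each edge of $\Lambda$.

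(b) Join the two stars along the legs $z,z'$, and replace the arcs using these legs by one arc for each pair. The hypothesis says that $t_i$ does not change at both turns of such an arc.

(c) In the star of $\Lambda$, put a new vertex on each of the legs $u$ and $v$. Join the one on $v$ to the one on $u$ by an edge of type $t(u)$ carrying the additional weight, and fill the triangle with a cell.
\end{proof}

A pair of vertices of equal type always satisfies the condition in (b).

\subsection{Suspensions}
Fix a type $b$. In this subsection we identify a type with the subset $p\subset I=\{1,\dots,k\}$ on which it differs from $b$. The opposite type is the complement $\bar p$. The condition for gluing becomes $t(u)\cap t(z)\subset t(u')\subset t(u)\cup t(z)$.

The \emph{suspension} $\Sigma G$ of a signed graph $G$ is obtained by adding two universal vertices, the \emph{poles} $\pn$ and $\ps$, of types $I$ and $\emptyset$. We say that $G$ is \emph{suspendable} if $\Sigma G$ is fillable for some weights on the poles. The empty graph is suspendable.

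\begin{lemma}\label{lemma: suspension}
Let $G$ and $G'$ be suspendable.
\begin{enumerate}
\item[(a)] Any graph obtained from $G\sqcup G'$ by identifying some pairs $(u,u')\in G\times G'$ of equal type is suspendable.
\item[(b)] $\Sigma G$ is fillable for all positive weights on the poles which make it balanced.
\item[(c)] Any gluing of $G$ and $G'$ as in Lemma \ref{lemma: moves}(b) is suspendable.
\item[(d)] Adding to $G$, or deleting from it, a vertex of type $\emptyset$ or $I$ gives a suspendable graph.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma \ref{lemma: moves}(c) we may assume $m(\pn)=m(\ps')$. Glue $\pn$ to $\ps'$ using the given pairs, the pair $(\ps,\pn')$, and all the pairs $(u,\pn')$ and $(\ps,u')$ with $u\in G$ and $u'\in G'$. Then contract the given pairs. The result is the required suspension, with poles $\ps$ and $\pn'$.

(b) Let $s_0,\dots,s_q$ be the arithmetic progression from the desired weight of $\ps$ to that of $\pn$. Divide the weights of $G$ by $q$. For large $q$, rescaling and Lemma \ref{lemma: moves}(c) show that the suspension of this graph is fillable with pole weights $(s_{j-1},s_j)$, for every $j$. Glue these $q$ suspensions in a chain as in (a), identifying the corresponding vertices.

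(c) Glue the suspensions with the additional pairs $(\pn,\pn')$ and $(\ps,\ps')$, and contract these.

(d) Apply Lemma \ref{lemma: moves}(a) to the vertex and the pole of its type, taking large pole weights.
\end{proof}

\begin{lemma}\label{lemma: basic}
The graphs with the following lists of types, and with all weights equal to $1$, are suspendable.
\begin{enumerate}
\item[(i)] The types $p,q,r$, where these sets or their complements partition $I$ (empty parts are allowed), with no edge or with the single edge $pq$.
\item[(ii)] The types $p,\bar p$, with no edge.
\item[(iii)] The types $p,q,\overline{p\cup q},\overline{p\cap q}$, for any $p$ and $q$, with the single edge $pq$.
\end{enumerate}
\end{lemma}
\begin{proof}
We name vertices by their types, with primes for second copies.

(i) Replacing $b$ by $-b$ exchanges the two cases, so suppose that $p,q,r$ partition $I$. The complete graphs on $\{\pn,p,q,r\}$ and $\{\pn',\ps,\bar r,r'\}$ are tetrahedral. Glue $r$ to $\bar r$ using the pairs $(\pn,\pn')$, $(\pn,r')$, $(p,\ps)$, $(q,\ps)$, and contract $\pn\pn'$. This gives the suspension of the graph with the edge $pq$. To remove that edge, glue $p$ to the vertex $\bar p$ of the tetrahedral graph $\{\pn',\ps',\bar p,p'\}$ using the pairs $(\pn,\pn')$, $(\ps,\ps')$, $(\pn,p')$, $(q,\ps')$, and contract $\pn\pn'$ and $\ps\ps'$.

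(ii) Delete the vertex $r=\emptyset$ in (i).

(iii) Let $z=q\setminus p$. By (i), the graph $\{p,z,\overline{p\cup q}\}$ with the edge $pz$ and the graph $\{q,\bar z,\overline{p\cap q}\}$ with the edge $q\bar z$ are suspendable. Glue $z$ to $\bar z$ using the pair $(p,q)$. This is allowed because $p\cap z\subset q\subset p\cup z$.
\end{proof}

\begin{proposition}\label{prop: poles}
Let $\Lambda$ be a balanced signed graph with two universal vertices of opposite types. Suppose that, for some $i$, every type with $i$-th coordinate $1$ occurs in $\Lambda$. Then $\Lambda$ is fillable.
\end{proposition}
\begin{proof}
Write $\Lambda=\Sigma G$, choosing $b$ with $b_i=-1$. By Lemma \ref{lemma: suspension}(b) it suffices to show that $G$ is suspendable. By Lemma \ref{lemma: suspension}(d) we may assume that the set $A$ of types of $G$ lies in the set $T$ of proper nonempty subsets of $I$. For $k=1$ there is nothing left to prove. The set $A$ contains every $p\in T$ with $i\in p$. Moreover, each $j\ne i$ lies in some $a\in A$ with $i\notin a$. Indeed, the type $\{i\}$ occurs, and the vertices whose type contains $j$ have the same total weight as those whose type contains $i$.

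Let $[p]$, for $p\in T$, be the standard basis of $\Q^T$, and put $[\emptyset]=[I]=0$. The \emph{vector} of a signed graph is $\sum m(v)[t(v)]$. The vectors of $G$ and of all suspendable graphs lie in
$$\mathcal B=\Big\{\mu\in\Q^T:\ \textstyle\sum_{p\ni j}\mu_p\text{ does not depend on }j\Big\}.$$
By Lemma \ref{lemma: suspension}(a), whether an edgeless graph is suspendable depends only on its vector. Indeed, identifying all pairs of equal type in two halved copies leaves one vertex of each type, and any edgeless graph with the same vector is assembled from rescaled copies of this one. The vectors of the suspendable edgeless graphs form a convex cone $\mathcal C\subset\mathcal B$ over $\Q$. By Lemma \ref{lemma: suspension}(c), for rational $s$,
\begin{equation}\label{eq: resolution}
\mu,\nu\in\mathcal C\ \text{ and }\ 0\le s\le\min(\mu_p,\nu_{\bar p})\quad\Longrightarrow\quad\mu+\nu-s([p]+[\bar p])\in\mathcal C.
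\end{equation}

\emph{Step 1: the closure $\overline{\mathcal C}$ contains every nonnegative vector of $\mathcal B$.} If $\mu\in\mathcal C$ and $0\le s\le\min(\mu_p,\mu_{\bar p})$, repeated use of (\ref{eq: resolution}) gives $j\mu-(j-1)s([p]+[\bar p])\in\mathcal C$ for all $j\geq 1$. Divide by $j$ and pass to the limit. We see that $\overline{\mathcal C}$ is closed under subtracting multiples of $[p]+[\bar p]$, as long as the result is nonnegative. By Lemma \ref{lemma: basic}(ii), it is also closed under adding them.

Modulo the vectors $[p]+[\bar p]$, the vectors from Lemma \ref{lemma: basic}(i) are the $\pm([p]+[q]-[p\cup q])$ with $p,q$ disjoint. Modulo these as well, $\mu\in\mathcal B$ equals $\sum_j(\sum_{p\ni j}\mu_p)[\{j\}]$, hence a multiple of $[I]=0$. So $\mu$ differs from an element of $\mathcal C$ by a combination of the $[p]+[\bar p]$, and Step 1 follows.

\emph{Step 2: for each $p\in T\setminus A$ there is $\kappa^p\in\mathcal C$, supported in $A$, with positive $\bar p$-coordinate.} Note that $i\notin p$, so $\bar p\in A$. If $p=\{j\}$, take $a\in A$ with $j\in a$ and $i\notin a$, and put $\kappa^p=[a]+[\bar p]+[\overline{a\setminus p}]$. Otherwise write $p=p'\sqcup p''$ with nonempty parts, and start from $[p']+[p'']+[\bar p]\in\mathcal C$. If $p'\notin A$, remove it by (\ref{eq: resolution}), using a multiple of $\kappa^{p'}$, which exists by induction on the cardinality. Do the same for $p''$.

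\emph{Step 3.} By Step 2 and (\ref{eq: resolution}), a coordinate $\mu_p$ with $p\notin A$ can be removed from a vector $\mu\in\mathcal C$ at the cost of changing the coordinates in $A$ by $O(\mu_p)$. By Step 1, $\mathcal C\cap\Q^A$ is therefore dense in the nonnegative part of $\mathcal B\cap\Q^A$. Being convex, it contains every vector of $\mathcal B\cap\Q^A$ whose coordinates in $A$ are all positive.

For each edge $uv$ of $G$, take the graph of Lemma \ref{lemma: basic}(iii) with $p=t(u)$ and $q=t(v)$. Delete its vertices of type $\emptyset$ or $I$, and remove any other vertex whose type is not in $A$ by gluing it to a graph from Step 2. We obtain a suspendable graph $G_{uv}$ with a single edge, and a type-preserving map $G_{uv}\to G$ sending this edge to $uv$. Rescale all these graphs by a small factor, and subtract their weights from those of $G$. The remaining weights are positive and their vector lies in $\mathcal B$, so they make the vertex set of $G$ a suspendable edgeless graph. Attaching the graphs $G_{uv}$ to it by Lemma \ref{lemma: suspension}(a) gives $G$.
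\end{proof}

\subsection{The general case}
The connectedness of the sides enters through the next proposition.

\begin{proposition}\label{prop: half}
Let $\Lambda$ be a balanced signed graph. Suppose that, for some $i$, the side $\{t_i=-1\}$ is connected and every type with $i$-th coordinate $1$ is the type of a universal vertex. Then $\Lambda$ is fillable.
\end{proposition}
\begin{proof}
After contractions, we may assume that the side $\{t_i=1\}$ consists of one universal vertex of each type. We argue by induction on the number of non-adjacent pairs of vertices, for all balanced weights at once. If there are none, Proposition \ref{prop: poles} applies. Otherwise the side $\{t_i=-1\}$ contains a path $a,b,c$ with $a$ and $c$ distinct and non-adjacent.

Let $Q$ be the set of vertices of the smallest face of $[-1,1]^k$ containing $t(a),t(b),t(c)$. Let $\Lambda_1$ be the subgraph induced on $a,b,c$ and on the vertices with type in $-Q$, together with a new universal vertex $z$ of type $-t(a)$. The mean of $t(a),t(b),t(c)$ is interior to that face, so $\Lambda_1$ admits positive balanced weights, which we take very small. On $\Lambda_1$, each coordinate $j\ne i$ which is constant on $Q$ is a fixed multiple $\pm t_i$. If we forget these coordinates, then Proposition \ref{prop: poles} applies, since $b$ and the vertex of type $-t(b)$ are universal. Restoring the coordinates by the same formulas throughout the subdivision, we see that $\Lambda_1$ is fillable.

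Let $\Lambda_2$ be obtained from $\Lambda$ by subtracting the weights of $\Lambda_1-z$ and adding a vertex $a'$, of type $t(a)$ and weight $m(z)$, adjacent to the vertices of $\Lambda_1-z$. It is balanced, and the graph underlying $\Lambda_2/aa'$ is $\Lambda$ with the additional edge $ac$. So $\Lambda_2$ is fillable, by induction and Lemma \ref{lemma: moves}(a). Glue $z$ to $a'$, pairing each vertex of $\Lambda_1-z$ with its copy in $\Lambda_2$, and contract these pairs. The result is $\Lambda$.
\end{proof}

\begin{theorem}\label{thm: fill}
Every admissible signed graph $\Lambda$ whose types span $\Q^k$ is fillable.
\end{theorem}
\begin{proof}
Let $z_1,\dots,z_s$ be the types which are not types of universal vertices. We argue by induction on $s$. If $s=0$, or if some coordinate is constant on $z_1,\dots,z_s$, then Proposition \ref{prop: half} applies, possibly after reversing that coordinate everywhere.

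Otherwise each coordinate takes both signs on these types. So there are points $y_1,\dots,y_s\in\R^k$, any two differing in every coordinate, such that $y_{j+1}-y_j$ has sign vector $z_j$ for all $j$ modulo $s$. (In the language of voting, they form a Condorcet cycle.) Take the complete graph on these points. Give the edge from $y_j$ to $y_l$ the sign vector of $y_l-y_j$ as its type, and a small rational weight $\epsilon$. For each vertex $v$ of $\Lambda$, add a vertex $o_v$, an edge of type $t(v)$ from each $y_j$ to $o_v$, and a leg of type $t(v)$ and weight $m(v)$ leaving $o_v$. Fill every triangle with a cell. For each edge $vv'$ of $\Lambda$ and each $j$, take the arc through $o_v,y_j,o_{v'}$.

Since the types span, the map $\Q^{V(\Lambda)}\to\Q^k$, $\mu\mapsto\sum\mu_vt(v)$, has a linear right inverse $\sigma$. Let $\Phi_j$ be the sum of the types of the edges from $y_j$ to the other $y_l$, so that $\sum_j\Phi_j=0$. Give the edge from $y_j$ to $o_v$ the weight $m(v)/s-\epsilon\sigma(\Phi_j)_v$, which is positive for small $\epsilon$.

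This complex is simply connected. It has no closed path of constant sign $t_i$: such a path cannot pass through any $o_v$, and along the complete graph the $i$-th coordinate would be monotone. In particular each sign changes twice around each triangle, and we have a subdivision of $\Lambda$. The link of $o_v$ is parallel. The link of $y_j$ is balanced, and is the graph $\Lambda$ with $s-1$ universal vertices added, one of which has type $z_j$. So it is admissible, and fillable by induction. We conclude by Lemma \ref{lemma: substitution}.
\end{proof}

\section{Characterization of the fibered faces that can be realised}\label{sec: char}
Let $n\ge2$, and let $\pm v_1,\dots,\pm v_k\in\Z^n$ be the $2k$ vertices of an $n$-dimensional convex polyhedron. They define the norm $\|\phi\|=\max_i|\phi(v_i)|$ on the dual of $\R^n$. The open cones over the top-dimensional faces of its unit ball are the $\pm C_i$, where
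$$C_i=\{\phi:\ \phi(v_i)>|\phi(v_j)|\text{ for all }j\ne i\}.$$

\begin{proposition}\label{prop: complex}
For every $J\subset\{1,\dots,k\}$ there are a signed complex $K$, positive integers $\ell,\lambda$ and an identification $H_1(K;\Z)=\ell\Z^n$ such that:
\begin{enumerate}
\item every link of $K$ is admissible, and its types span $\Q^k$;
\item $u_i=\lambda v_i$ and $C_i\subset U_i$ for every $i$;
\item $K$ has an $i$-saddle if and only if $i\in J$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first build a complex adapted to the cube of dimension $k$, and then kill its surplus homology.

\medskip\noindent\emph{Step 1: an arrangement.} The hyperplanes $\langle w,y\rangle\in\Z$, for $w\in\{\pm1\}^k$, cut $\R^k$ into bounded convex \emph{chambers}. Consider the dual $2$-complex, which has a vertex for each chamber, an edge for each facet and a cell for each face of codimension two. It is simply connected. An edge crossing a facet normal to $w$, in the direction of $w$, gets type $w$. Its weight is the volume of the projection of the facet along a standard basis vector $\mathbf e_i$, which is rational and independent of $i$. Thus $m(e)t_i(e)$ is the flux of the constant field $\mathbf e_i$ through the facet.

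The links are balanced by the divergence theorem, and their types span $\Q^k$. The facets of a chamber with $t_i=1$ project along $\mathbf e_i$ to a subdivision of a convex polyhedron, and so do those with $t_i=-1$. Hence the sides are connected. Since $\mathbf e_i$ is transverse to all the hyperplanes, $t_i$ changes twice around each cell.

Let $\pi:\R^k\to\R^n$ send $\mathbf e_i$ to $v_i$. Let $K_0$ be the quotient of the dual complex by $Z_0=\Z^k\cap\ker\pi$. We still call its vertices chambers. We have $\pi_1(K_0)=Z_0$, and the lattice $\pi(\Z^k)$ acts freely on $K_0$. A function $f$ on vertices \emph{has slope} $\phi$ if $f(c+z)=f(c)+\phi(z)$ for all $z$ in the lattice that is acting.

If $\phi\in\overline{C_i}$, then $\phi\circ\pi=\sum_{w_i=1}a_w\langle w,\cdot\rangle$ with all $a_w\ge0$. If $\phi\in C_i$, we take all $a_w>0$. The function $g_\phi=\sum a_w\lfloor\langle w,\cdot\rangle\rfloor$ is constant on open chambers, descends to $K_0$ and has slope $\phi$. It does not decrease along the edges with $t_i=1$, and it increases strictly along them if $\phi\in C_i$.

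\medskip\noindent\emph{Step 2: clusters.} For an integer $r$, the convex set $\Omega=\{\|y\|_1\le r\}$ is a union of chambers. Let $\Gamma$ be the set of their images in $K_0$. It spans a connected subgraph, whose loops generate $Z_0$ if $r$ is large. Fix such an $r$.

For each $i$, all chambers of $\Omega$ but one are the origin of an edge with $t_i=1$ ending in $\Omega$. To see this, follow the segment from a generic point of the chamber to $r\mathbf e_i$. Along it, each $\langle w,\cdot\rangle$ with $w_i=1$ increases to $r$. So either the segment leaves the chamber through such an edge, or the chamber is the one on which all these functions lie between $r-1$ and $r$. The same holds for $t_i=-1$.

For each $i$, choose an integral generator $\rho$ of each extremal ray of $\overline{C_i}$, with its function $g_\rho$. Take $\ell$ such that $\ell\Z^n\subset\pi(\Z^k)$, the translates of $\Gamma$ under $\ell\Z^n$ are disjoint, and all $|g_\rho|<\ell/2$ on $\Gamma$. From now on the acting lattice is $\ell\Z^n$. A \emph{cluster} is a translate of $\Gamma$, or a single chamber outside these translates. The function
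$$f_\rho=\ell\,\lfloor g_\rho/\ell+1/2\rfloor$$
has slope $\rho$, is constant on each cluster, and does not decrease along the edges with $t_i=1$.

Choose $\phi_i\in C_i$. Perturb $g_{\phi_i}$ by a small invariant function to get a function $g_i$ which is injective on $\Gamma$ and still increases strictly along the edges with $t_i=1$. By the above:
\begin{center}
$(\dagger)$\quad each chamber of a cluster, other than the one where $g_i$ is largest (resp.\ smallest),\\ is the origin of an edge with $t_i=1$ (resp.\ $t_i=-1$) ending in that cluster.
\end{center}

\medskip\noindent\emph{Step 3: the complex.} Put $g=(g_1,\dots,g_k)$, and let $\delta>0$ be the least absolute increment of any $g_i$ along an edge. Let $P\subset\R^k$ be a generic small perturbation of a fine grid in a large cube, and let $\mathcal R$ be the set of pairs $(p,q)\in P^2$ with $\|p-q\|_\infty<\delta$. The graph on $P$ defined by $\mathcal R$ is connected.

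The vertices of a new complex $\widetilde K$ are the pairs $(c,p)$, where $c$ is a chamber and $p\in P$. Put $h(c,p)=g(c)+p$. There are two kinds of edges:
\begin{itemize}
\item a \emph{horizontal edge} $(e,p,q)$ from $(c,p)$ to $(c',q)$, for each edge $e$ of $K_0$ from $c$ to $c'$ and each $(p,q)\in\mathcal R$; its reverse is $(\bar e,q,p)$;
\item a \emph{cluster edge} between any two distinct vertices lying over the same cluster.
\end{itemize}
The type of an edge is the sign vector of the increment of $h$, which has no zero coordinate as $P$ is generic. The edge $(e,p,q)$ has type $t(e)$. Since the cube is large, for distinct $c,c'\in\Gamma$ all $2^k$ types occur among the cluster edges from $\{c\}\times P$ to $\{c'\}\times P$.

Fix a bound which is at least $4$ and at least the length of every cell of $K_0$. Attach a cell along each cyclically reduced closed path, of length within this bound, around which every $t_i$ changes exactly twice. This includes all bigons and triangles, the cells of each \emph{sheet} $K_0\times\{p\}$, and the \emph{squares} formed by $(e,p,p)$, $(e,q,q)$ and two cluster edges, for all $p\ne q$.

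For each $i\in J$, choose $p^1,\dots,p^4\in P$ which increase in every coordinate other than $i$ and satisfy $\max(p^1_i,p^3_i)<\min(p^2_i,p^4_i)$. For each chamber $c$, attach a cell along the cycle of cluster edges through $(c,p^1),\dots,(c,p^4)$. It is an $i$-saddle, and not a $j$-saddle for $j\ne i$. The finite complex $K=\widetilde K/\ell\Z^n$ then satisfies (3).

\medskip\noindent\emph{Step 4: homology and cones.} The part of $\widetilde K$ over a cluster is simply connected, thanks to the bigons and triangles. Using triangles and squares, any horizontal edge can be moved into a fixed sheet at the cost of cluster edges. Since clusters are connected in $K_0$, every loop can be moved into that sheet. The fundamental group of the sheet is generated by loops over $\Gamma$, which are trivial in $\widetilde K$. So $\widetilde K$ is simply connected and $H_1(K;\Z)=\ell\Z^n$.

Any $\phi\in C_i$ can be written as $\eta\phi_i+\sum b_\rho\rho$, with $\eta>0$ and $b_\rho\ge0$, where $\rho$ runs over the chosen generators for $\overline{C_i}$. The function $\eta h_i(c,p)+\sum b_\rho f_\rho(c)$ has slope $\phi$ and increases strictly along every edge of $\widetilde K$ with $t_i=1$. Its coboundary shows that $\phi\in U_i$.

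\medskip\noindent\emph{Step 5: the sides are connected.} Consider the side $\{t_i=1\}$ of the link of $(c,p)$; the other sign is symmetric. By Step 1, its edges of the form $(e,p,p)$ span a nonempty connected subgraph. Each $(e,p,q)$ with $q\neq p$ is adjacent to $(e,p,p)$ through a triangle. The cluster edges are pairwise adjacent. It remains to show that, if the side contains cluster edges, one of them is adjacent to a horizontal edge of the side.

If some $q\in P$ has $q_i>p_i$, the cluster edge to $(c,q)$ is adjacent to every $(e,p,p)$ through a square. Otherwise, a cluster edge of the side ends over a chamber $c'$ with $g_i(c')>g_i(c)$. By $(\dagger)$ there is an edge $e$ with $t_i(e)=1$ from $c$ into the same cluster, and $(e,p,p)$ forms a bigon with a cluster edge of the same type.

\medskip\noindent\emph{Step 6: weights.} All choices are made invariantly under $\ell\Z^n$. Let $\epsilon>0$ be small and rational. Give weight $\epsilon$ to the cluster edges over a single chamber. For distinct $c,c'$ in a cluster, share a total weight $\epsilon$ equally among the cluster edges of each given type from $\{c\}\times P$ to $\{c'\}\times P$. Let $\epsilon\Phi(c,p)$ be the sum of $m\cdot t$ over the cluster edges leaving $(c,p)$. As the $2^k$ types add up to zero, $\sum_p\Phi(c,p)=0$.

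Let $\sigma_c$ be a rational linear right inverse of $\mu\mapsto\sum_e\mu_et(e)$, where $e$ runs over the edges of $K_0$ leaving $c$. Let $\nu(p)$ be the proportion of the pairs in $\mathcal R$ with first entry $p$. All links are balanced provided that
$$\sum_q m(e,p,q)=\nu(p)m(e)-\epsilon\,\sigma_c(\Phi(c,p))_e$$
for every $p$ and every oriented edge $e$, where $c$ is the origin of $e$. For $e$ and $\bar e$ together, these equations prescribe the row and column sums of a matrix supported on $\mathcal R$, with total $m(e)$ in both cases. For $\epsilon=0$, the constant $m(e)/|\mathcal R|$ is a solution. The bipartite graph on $P\sqcup P$ defined by $\mathcal R$ is connected, so any row and column sums with equal totals are attained by some rational matrix supported on $\mathcal R$. Hence there is a positive rational solution for small $\epsilon$. This proves (1).

Finally, the coboundary of $f_\rho$ vanishes on cluster edges, and the horizontal edges over $e$ have total weight $m(e)$. So $\rho(u_i)$ can be computed in $K_0/\ell\Z^n$. This is the dual $2$-complex of the arrangement in a $k$-dimensional torus, of integer volume $\lambda$. There the fluxes of $\mathbf e_i$ define the homology class $\lambda\mathbf e_i$. Thus $\rho(u_i)=\lambda\rho(v_i)$ for all the chosen $\rho$. They span the dual of $\R^n$, so $u_i=\lambda v_i$.
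\end{proof}

\begin{theorem}\label{thm: main}
Let $n\ge2$, let $\|\cdot\|$ be a norm on $\R^n$ whose unit ball is a polyhedron with rational vertices, and let $\mathcal F=-\mathcal F$ be any set of top-dimensional faces of this ball. There exist a closed oriented hyperbolic $3$-manifold $M$, an isomorphism $H^1(M;\Z)\cong\Z^n$ and an integer $D>0$ such that $x_M=D\|\cdot\|$ and the fibered cones of $M$ are exactly the open cones over the faces in $\mathcal F$.
\end{theorem}
\begin{proof}
After multiplying the norm by an integer, the vertices $\pm v_i$ of the dual ball are integral. Let $J$ be the set of indices $i$ such that the face under $C_i$ is not in $\mathcal F$. The links of the complex $K$ of Proposition \ref{prop: complex} are fillable by Theorem \ref{thm: fill}. Apply Lemma \ref{lemma: substitution}, and then Theorem \ref{thm: model} with $N$ divisible by $\ell$. We get a closed oriented hyperbolic manifold $M$ with $H^1(M;\Z)=\ell^{-1}\Z^n$ and
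$$x_M(\phi)=N\lambda\,\phi(v_i)=N\lambda\|\phi\|\qquad\text{for }\phi\in C_i.$$
The union of the cones $\pm C_i$ is dense, so $x_M=N\lambda\|\cdot\|$ everywhere. The cones $\pm C_i$ are fibered if and only if $i\notin J$. In the standard basis of $\ell^{-1}\Z^n$, the factor becomes the integer $N\lambda/\ell$.
\end{proof}

\begin{corollary}\label{cor: bns}
Let $n\ge2$. A subset of $S^{n-1}$ is the Bieri--Neumann--Strebel invariant of the fundamental group of a closed oriented hyperbolic $3$-manifold, in an integral basis, if and only if it is the radial projection of a symmetric union of open top-dimensional faces of a symmetric compact convex $n$-dimensional polyhedron with rational vertices.
\end{corollary}
\begin{proof}
By \cite[Theorem E]{bns}, the invariant is the radial projection of the union of the open fibered faces. Apply Theorems \ref{thm: thurston} and \ref{thm: main}.
\end{proof}

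\begin{corollary}
Let $C\subset\R^n$, $n\ge2$, be the interior of an $n$-dimensional rational polyhedral cone containing no line. There is a closed oriented hyperbolic $3$-manifold whose fibered cones, in an integral basis, are exactly $C$ and $-C$.
\end{corollary}
\begin{proof}
Take a compact section $F$ of $\overline C$ by a rational affine hyperplane, so that $\overline C$ is the cone over $F$. Apply Theorem \ref{thm: main} to the convex hull of $F\cup-F$, with $\mathcal F=\{F,-F\}$.
\end{proof}

\section{The size of the scaling factor}\label{sec: count}
We now show that manifolds with all faces fibered realise very few norms of a given size. The reason is that the Alexander polynomial is expressed by determinants whose size is linear in the Thurston norm. In this section, implied constants depend only on $n$, and $t^a=t_1^{a_1}\cdots t_n^{a_n}$ denotes a monomial.

\begin{lemma}\label{lemma: patterns}
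Let $r\ge2$. Consider the nonzero Laurent polynomials $\det(A_0+\sum_{s=1}^rt^{a_s}A_s)$, where the $A_s$ are complex square matrices of any size, $A_1,\dots,A_r$ have rank at most one, and $a_s\in\Z^n$ satisfies $\|a_s\|_\infty\le r$. These polynomials have at most $\exp(O(r^2\log r))$ different supports.
\end{lemma}
\begin{proof}
There are $\exp(O(r\log r))$ choices for the $a_s$, so we may fix them. Let $f(y)=\det(A_0+\sum y_sA_s)$ and choose $y^0\in\mathbb C^r$ with $f(y^0)\ne0$. Write each $A_s$, $s\geq 1$, as a column times a row. The identity $\det(1+XY)=\det(1+YX)$ then gives an $r\times r$ matrix $B$ with
$$f(y)=f(y^0)\det\big(1+\operatorname{diag}(y-y^0)B\big).$$
Substitute $y_s=t^{a_s}$. Up to the factor $f(y^0)$, the coefficients are the values of at most $(2r^2+1)^n$ fixed polynomials, of degree at most $2r$, in the $r^2+r$ entries of $B$ and $y^0$. By \cite[Theorem 1.1]{rbg}, a list of $m$ polynomials of degree at most $d$ in $q$ variables has at most $\binom{md+q}{q}$ patterns of vanishing. The bound follows.
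\end{proof}

\begin{lemma}\label{lemma: nerve}
Let $M$ be a closed oriented hyperbolic $3$-manifold, and let $\phi_1,\dots,\phi_n\in H^1(M;\Z)$ have Thurston norm at most $L$. There are a finite simplicial complex $Y$ with vertex degrees $O(1)$, disjoint connected subcomplexes $Y_V\subset Y$, and $\pi_1$-surjective maps $Y_V\to S^1$, such that:
\begin{enumerate}
\item $M$ is homotopy equivalent to the union of $Y$ and the mapping cylinders of these maps;
\item $(\phi_1,\dots,\phi_n)$ is represented on $Y$ by a $\Z^n$-valued cocycle $\omega$ with $\sum_e\|\omega(e)\|_1=O(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $2\varepsilon$ be a universal Margulis constant and put $\delta=\varepsilon/100$. The points lying on an essential loop shorter than $\varepsilon$ form disjoint open tubes $V$, whose lifts to $\mathbb H^3$ are convex. Take the open balls of radius $2\delta$ centred at a maximal $\delta$-separated subset of the complement of the tubes. Let $W$ be their union and $Y$ their nerve. The vertex degrees of $Y$ are bounded by a comparison of volumes.

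By the Margulis lemma, a lifted ball meets at most one lifted tube. So the nonempty sets $B\cap V$, for $B$ a ball, form a cover of $W\cap V$ with contractible nonempty intersections, and the nerves $Y_V$ of these covers are disjoint subcomplexes of $Y$. The set $W\cap V$ contains a collar of $\partial V$, which every nonempty $B\cap V$ meets. Hence it is connected and carries $\pi_1(V)$. The nerve lemma gives (1).

Represent the dual of $\phi_j$ by a norm-minimising surface whose components have genus at least two. Triangulate each component with one vertex, and straighten. We get an integral cycle made of at most $3L$ geodesic triangles, so of area at most $3\pi L$. Choose independently a uniformly random point in each ball, and realise each edge of $Y$ by the short geodesic between the two points. The algebraic intersection numbers of these segments with the cycle form a cocycle representing $\phi_j$. By Crofton's formula, the expected number of intersections with one segment is at most a constant times the area of the cycle within distance $10\delta$ of the centre of either ball. These neighbourhoods overlap a bounded number of times. So the expected total, over all edges and all $j$, is $O(L)$. This gives (2).
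\end{proof}

\begin{theorem}\label{thm: count}
For each $n\ge2$ there is a constant $C$ such that, for $L\ge2$, at most $\exp(CL^2\log L)$ of the $L$-bounded norms on $\R^n$ are, in an integral basis, the Thurston norm of a closed oriented hyperbolic $3$-manifold with all top-dimensional faces fibered.
\end{theorem}
\begin{proof}
Let $M$ be such a manifold, with basis $\phi_1,\dots,\phi_n$. As $n\ge2$, the Thurston norm of a fibered class equals the width, in that direction, of the Newton polytope of the Alexander polynomial $\Delta_M$ \cite[Theorem 1.1]{mcmullen}. So $\Delta_M\ne0$, and its Newton polytope determines $x_M$. Up to a unit, $\Delta_M$ is the torsion of the chain complex of $M$ with twisted coefficients in $\Q(t_1,\dots,t_n)$. This torsion is a homotopy invariant, again up to a unit \cite[Theorems 14.12 and 4.7]{turaev}. We compute it on the space given by Lemma \ref{lemma: nerve}.

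Order the vertices of $Y$. The twisted boundary of a simplex $[y_0,\dots,y_q]$ differs from the ordinary one only by the factor $t^{\omega(y_0y_1)}$ on the face opposite to $y_0$. So the boundary matrices of $Y$ and of all the $Y_V$ have $O(L)$ nonconstant entries in total, each a monomial with exponent $O(L)$. The full chain complex is the mapping cone of
$$\bigoplus_VC_*(Y_V)\longrightarrow C_*(Y)\oplus\bigoplus_VC_*(S^1_V),$$
where each circle has one vertex and one edge. Let $c_V\in\Z^n$ be the value of $(\phi_1,\dots,\phi_n)$ on $S^1_V$.

If $c_V\ne0$, then $\omega$ takes a nonzero multiple of $c_V$ on some embedded cycle of $Y_V$. So there are $O(L)$ such tubes, and each $c_V$ is $O(L)$. The subcomplex $C_*(S^1_V)$ is acyclic, with torsion $(t^{c_V}-1)^{-1}$. Let $C'$ be the quotient of the full complex by all these subcomplexes.

If $c_V=0$, then $\omega$ has a primitive $u$ on $Y_V$, which we take to vanish at some vertex. The values of $u$ are $O(L)$, and the number of its nonzero values is at most the number of edges of $Y_V$ on which $\omega\ne0$. The map $C_*(Y_V)\to C_*(S^1_V)$ is the untwisted one, multiplied by $t^{-u(y_0)}$ on the simplex $[y_0,\dots,y_q]$. It has a single row in each of the degrees $0$ and $1$. So each nonzero value of $u$ contributes a monomial times a matrix of rank at most one.

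Therefore every nonzero minor of a boundary matrix of $C'$ is as in Lemma \ref{lemma: patterns}, with $r=O(L)$. The torsion $\tau(C')$ is an alternating product of such minors, one in each degree \cite[Theorem 2.2]{turaev}, and the number of degrees is bounded. By multiplicativity of the torsion, up to a unit,
$$\Delta_M\cdot\prod_{c_V\ne0}(t^{c_V}-1)=\tau(C').$$
Newton polytopes add under products, and Minkowski addition is cancellative. Hence $x_M$ is determined by the supports of these minors and by the nonzero vectors $c_V$. There are $\exp(O(L^2\log L))$ possibilities for these data.
\end{proof}

Call a norm \emph{integral} if its dual ball is a polyhedron with vertices in $\Z^n$.

\begin{corollary}\label{cor: unbounded}
Fix $n\ge4$ and $D_0\ge1$. Among the integral $L$-bounded norms on $\R^n$, consider those for which the conclusion of Theorem \ref{thm: main} holds with all top-dimensional faces fibered and with $D\le D_0$. Their proportion tends to $0$ as $L\to\infty$. In particular, $D$ cannot be bounded in terms of $n$.
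\end{corollary}
\begin{proof}
By Theorem \ref{thm: count}, applied with the bound $D_0L$, there are at most $\exp(C'L^2\log L)$ such norms, where $C'$ depends on $n$ and $D_0$. By \cite{bl}, the convex hull of the integral points in the Euclidean ball of radius $L$ has at least $cL^{n(n-1)/(n+1)}\ge cL^{12/5}$ vertices, for some $c=c(n)>0$ and all large $L$. Keep $n$ linearly independent pairs of opposite vertices, and choose any subset of the other pairs. The convex hulls are the dual balls of at least $2^{cL^{12/5}/2-n}$ different integral $L$-bounded norms.
\end{proof}

\begin{remark}
The fibering hypothesis in Theorem \ref{thm: count} is used only to know that the Alexander norm equals the Thurston norm. We do not know whether a bound of this kind holds for all closed hyperbolic $3$-manifolds, nor whether $D$ can be bounded when $n=3$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{agolsmall} I. Agol, \emph{Small 3-manifolds of large genus}, Geom. Dedicata 102 (2003).
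\bibitem{agol} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).
\bibitem{bt} J. Baik and P. Tranchida, \emph{Thurston unit ball of a family of $n$-chained links and their fibered face}, arXiv:2303.02288.
\bibitem{bl} I. B\'ar\'any and D. G. Larman, \emph{The convex hull of the integer points in a large ball}, Math. Ann. 312 (1998).
\bibitem{bb} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).
\bibitem{bns} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).
\bibitem{bd} J. F. Brock and N. M. Dunfield, \emph{Norms on the cohomology of hyperbolic 3-manifolds}, Invent. Math. 210 (2017).
\bibitem{ck} A. Chambolle and L. Kreutz, \emph{Crystallinity of the homogenized energy density of periodic lattice systems}, arXiv:2106.08111.
\bibitem{cigna} A. V. Cigna, \emph{The Thurston norm of graph manifolds}, arXiv:2412.03437.
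\bibitem{cigna2} A. V. Cigna, \emph{Sutured manifold hierarchies and the Thurston norm}, arXiv:2604.19611.
\bibitem{dr} N. M. Dunfield and D. Ramakrishnan, \emph{Increasing the number of fibered faces of arithmetic hyperbolic 3-manifolds}, Amer. J. Math. 132 (2010).
\bibitem{flt} S. Friedl, W. L\"uck and S. Tillmann, \emph{Groups and polytopes}, arXiv:1611.01857.
\bibitem{gabai} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem{jnw} K. Jankiewicz, S. Norin and D. T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu 20 (2021).
\bibitem{kitayama} T. Kitayama, \emph{A survey of the Thurston norm}, arXiv:2108.08645.
\bibitem{kw} S. Kratsch and M. Wahlstr\"om, \emph{Representative sets and irrelevant vertices: new tools for kernelization}, J. ACM 67 (2020).
\bibitem{lackenby} M. Lackenby, \emph{Taut ideal triangulations of 3-manifolds}, Geom. Topol. 4 (2000).
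\bibitem{mcmullen} C. T. McMullen, \emph{The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem{psv} N. Pacheco-Tallaj, K. Schreve and N. G. Vlamis, \emph{Thurston norms of tunnel number-one manifolds}, arXiv:1803.05097.
\bibitem{rbg} L. R\'onyai, L. Babai and M. K. Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. 14 (2001).
\bibitem{sane} A. K. Sane, \emph{On dual unit balls of Thurston norms}, arXiv:2004.04407.
\bibitem{scharlemann} M. Scharlemann, \emph{Sutured manifolds and generalized Thurston norms}, J. Differential Geom. 29 (1989).
\bibitem{thurston82} W. P. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).
\bibitem{norm} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339.
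\bibitem{turaev} V. Turaev, \emph{Introduction to combinatorial torsions}, Birkh\"auser, 2001.
\bibitem{waldhausen} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\end{thebibliography}

\end{document}
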